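\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\bary}{\operatorname{bar}}
\newcommand{\HN}{\mathcal H^N}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\bX}{\overline X}
\newcommand{\bW}{\overline W}
\newcommand{\bZ}{\overline Z}
\newcommand{\tY}{\widetilde Y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Volume entropy and splitting]{Volume entropy and splitting over locally symmetric spaces}
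\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp form of the Besson--Courtois--Gallot inequality for maps that lower the dimension. The source is an oriented non-collapsed $\RCD$ space. The target is covered by a product of rank one symmetric spaces of dimension at least three. The role of the degree is played by the spherical volume of the homology class of the fibre, which is arbitrary. When equality holds, the source is locally a metric product over the target. As a consequence, spherical volume is multiplicative whenever one factor is such a target. We also obtain a sharp entropy bound for fibre bundles, and entropy rigidity for $\RCD$ spaces in every degree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact length space of dimension $N$ and $\bX\to X$ a connected Galois covering. Its \emph{volume entropy} and \emph{normalized entropy} are
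\[
h(\bX)=\limsup_{R\to\infty}\frac{\log\HN(B(x,R))}{R},\qquad
\E(\bX)=\Big(\frac{h(\bX)^2}{4N}\Big)^{N/2}\HN(X).
\]
The second quantity does not change when the metric is scaled.

Throughout, $Y$ is a closed oriented $n$-manifold with universal cover
\[
\tY=Y_1\times\dots\times Y_k .
\]
Each $Y_i$ is a negatively curved symmetric space of dimension $n_i\ge3$ and entropy $h_i$. The factors are scaled so that $h_i^2/n_i$ does not depend on $i$. We write $h_0=h(\tY)$, so that $h_i^2/n_i=h_0^2/n$. The lattice $\pi_1(Y)$ may be irreducible.

If $X$ is an $n$-manifold and $f:X\to Y$ is continuous, then $\E(\widetilde X)\ge|\deg f|\,\E(\tY)$. For $f$ of nonzero degree, equality characterizes coverings. This is due to Besson--Courtois--Gallot \cite{BCG95} for $k=1$ and to Connell--Farb \cite{CF} for products. Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei \cite{CDNPSW} extended the case $k=1$ to non-collapsed $\RCD$ spaces. Their rigidity statement assumes that two indices of $f$ agree.

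In these theorems the source and the target have the same dimension. Here we allow $N=n+m$ with any $m\ge0$. Let $\Gamma$ be the deck group of $\bX$, and let $p:\Gamma\to\pi_1(Y)$ be a surjection with kernel $\Lambda$. A generic fibre of a map $X\to Y$ inducing $p$ is an $m$-cycle. It defines the \emph{fibre class} $[X]_\Lambda\in H_m(\Lambda;\Z)$, which is the degree when $m=0$.

We measure this class by its \emph{spherical volume} $T(\Lambda,[X]_\Lambda)$. Roughly, this is the least volume of a cycle representing the class in the unit sphere of $\ell^2(\Lambda)$, taken modulo $\Lambda$. In degree zero it is the absolute value. Precise definitions are in Section~\ref{sec:T}. For a closed oriented manifold $Z$ we put $T(Z)=T(\pi_1(Z),[Z])$.

Our first main result is:

\begin{Theorem}\label{thm:main}
Let $(X,d,\HN)$ be a compact oriented $\RCD(\kappa,N)$ space without boundary, with $N=n+m$. Let $\bX$, $\Gamma$, $p$ and $\Lambda$ be as above. Then
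\begin{equation}\label{eq:main}
\E(\bX)\ \ge\ \E(\tY)\;T(\Lambda,[X]_\Lambda).
\end{equation}
Suppose that the two sides are equal and positive. Then, after scaling the metric of $X$, there is an isometric splitting
\[
\bX=\tY\times\bZ .
\]
The group $\Gamma$ preserves the splitting and acts on $\tY$ through $p$. If $m=0$, then $\bZ$ is a point. If $X$ is a smooth Riemannian manifold, then a finite cover of $X$ is a Riemannian product $Y'\times Z$, where $Y'$ covers $Y$, $Z=\bZ/\Lambda$, and $\E(\bZ)=T(\Lambda,[Z])$.
\end{Theorem}

Nothing is assumed about the fibre or the group $\Lambda$. The inequality comes from our second main result, which concerns only group homology. Every class $\alpha\in H_{n+m}(\Gamma;\Z)$ has a fibre class $\alpha_\Lambda\in H_m(\Lambda;\Z)$.

\begin{Theorem}\label{thm:hom}
For every extension $1\to\Lambda\to\Gamma\to\pi_1(Y)\to1$ of countable groups and every $\alpha\in H_{n+m}(\Gamma;\Z)$,
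\begin{equation}\label{eq:hom}
T(\Gamma,\alpha)\ \ge\ T(Y)\;T(\Lambda,\alpha_\Lambda).
\end{equation}
Equality holds when $\Gamma=\pi_1(Y)\times\Lambda$ and $\alpha=[Y]\times\beta$. In particular, for every closed oriented manifold $Z$,
\[
T(Y\times Z)=T(Y)\,T(Z).
\]
\end{Theorem}

Here $T(Y)=\E(\tY)$, as is known from \cite{BCG95,CF} and as the proof also shows. For $m=0$, Theorem~\ref{thm:main} gives rigidity in every degree, including for targets of higher rank.

\begin{Corollary}\label{cor:deg}
Let $X$ be as in Theorem~\ref{thm:main}, with $N=n$. Let $f:X\to Y$ be continuous of nonzero degree, and let $\bX$ be the cover corresponding to $\ker f_*$. Then
\[
h(\bX)^N\,\HN(X)\ge|\deg f|\;h_0^N\,\Vol(Y).
\]
Equality holds if and only if, after scaling, $f$ is homotopic to a Riemannian covering.
\end{Corollary}

For $m>0$ we obtain the following for fibre bundles.

\begin{Corollary}\label{cor:bundle}
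Let $Z\to E\to Y$ be a smooth bundle of closed connected oriented manifolds. Every Riemannian metric on $E$ satisfies
\[
\E(\widetilde E)\ge \E(\tY)\,T(Z).
\]
If $T(Z)>0$ and some metric attains equality, then the monodromy $\pi_1(Y)\to\operatorname{Out}(\pi_1Z)$ has finite image, and the metric is finitely covered by a product.
\end{Corollary}

For example, a fibre of genus at least two has $T(Z)=\pi|\chi(Z)|/4$ \cite{BCG91,BCG95}. A surface bundle over $Y$ therefore has normalized entropy at least that of the best product metric, and strictly more if its monodromy is infinite. We can also compute minimal entropies that come from no locally symmetric metric.

\begin{Corollary}\label{cor:three}
Let $Z$ be a closed oriented aspherical $3$-manifold, and let $v(Z)$ be the total volume of its hyperbolic pieces. The infimum of the normalized entropy over all Riemannian metrics on $Y\times Z$ is $3^{-3/2}\,v(Z)\,\E(\tY)$.
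\end{Corollary}

\begin{Remark}
These results do not settle the minimal entropy conjecture in higher rank. We do not allow $\tY$ to have an irreducible factor of higher rank or a hyperbolic plane factor, because Lemma~\ref{lem:BCG} is not available there; see \cite{CFsurvey}. Such spaces may occur in the fibre, but we do not compute their spherical volume. Also, we assume that $X$ is oriented, which is not assumed in \cite{CDNPSW}.
\end{Remark}

\subsection{The barycenter technique and organization of the paper}

Spherical volume, and the Jacobian estimate for the barycenter map on the Hilbert sphere, are due to Besson--Courtois--Gallot \cite{BCG91,BCG95}. Ruan \cite{Ruan} corrected the estimate for the Cayley plane, and Connell--Farb \cite{CF} extended it to products. Song \cite{Song} formulated spherical volume for homology classes by means of currents, and Jang \cite{Jang} used this framework for products of rank one spaces. Products of hyperbolic planes are studied by a different method in \cite{Merlin}.

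For general products, Babenko--Sabourau \cite{BS} compare entropy seminorms, without an exact formula. For fibre bundles, L\"oh--Moraschini \cite{LM} give vanishing criteria for minimal entropy, and Hoster--Kotschick \cite{HK} give lower bounds for simplicial volume. We know of no earlier sharp inequality, or splitting theorem, with an arbitrary fibre.

The proofs have three ingredients.
\begin{enumerate}
\item We slice a cycle in the Hilbert sphere by the barycenter map. Each slice is a competitor for the spherical volume of the fibre class, so no calibration of that class is needed.
\item In the case of equality we pass to a limit measure on the Busemann compactification. This device comes from Ledrappier--Wang \cite{LW}, who use it under a Ricci bound. Here a first variation of volume shows that the limit densities are harmonic. This replaces the uniform Lipschitz estimates of \cite{BCG95,CDNPSW}.
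\item We differentiate an isotropy identity to show that the limit barycenter map is totally geodesic. The splitting follows by comparing distances, without Lipschitz volume rigidity.
\end{enumerate}

Section~\ref{sec:prelim} collects background, and Section~\ref{sec:T} defines the invariants. Section~\ref{sec:ineq} proves the inequalities. Section~\ref{sec:rigid} deduces the splitting from Proposition~\ref{prop:limit}, whose proof is deferred to Section~\ref{sec:limit}. The corollaries are proved in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{$\RCD$ spaces}

We call a compact $\RCD(\kappa,N)$ space $(X,d,\HN)$ \emph{oriented without boundary} if it is equipped with an integral $N$-current $[X]$, in the sense of \cite{AK}, with zero boundary and mass measure $\HN$. See \cite{Honda,BBP} for the relation to other definitions. Closed oriented Riemannian manifolds are examples.

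The cover $\bX$ is again a non-collapsed $\RCD(\kappa,N)$ space \cite{MW}. In particular it is proper and geodesic. We use the following facts about it.

\smallskip\noindent
(R1) It is $N$-rectifiable, with a Euclidean metric $g$ on almost every tangent space \cite{MN}. Lipschitz functions have differentials almost everywhere, and the area formula holds. A locally Lipschitz function with $|\nabla u|\le L$ almost everywhere is $L$-Lipschitz.

\smallskip\noindent
(R2) The distance $d_z$ to a point $z$ has $|\nabla d_z|=1$ almost everywhere. Outside $B(z,1)$ its Laplacian is a measure bounded above by $C(\kappa,N)\HN$ \cite{G15}. Harmonic functions obey the strong maximum principle \cite{GR}.

\smallskip\noindent
(R3) Call $u$ \emph{regular} if $u$ and $\Delta u$ are locally Lipschitz. By \cite{G18} and the cut-off functions of \cite{MN}, a regular function has a Hessian in $L^2_{\rm loc}$, controlled by local bounds for $|\nabla u|$ and $|\Delta u|$. For regular $u,u_1,u_2$, the products $\ip{\nabla u_1}{\nabla u_2}$ lie in $W^{1,2}_{\rm loc}$, and
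\begin{equation}\label{eq:koszul}
\begin{split}
2\Hess u(\nabla u_1,\nabla u_2)={}&\ip{\nabla u_1}{\nabla\ip{\nabla u}{\nabla u_2}}+\ip{\nabla u_2}{\nabla\ip{\nabla u}{\nabla u_1}}\\
&-\ip{\nabla u}{\nabla\ip{\nabla u_1}{\nabla u_2}} .
\end{split}
\end{equation}

\smallskip\noindent
(R4) Let $\mu_0,\mu_1$ be probability measures with bounded densities and bounded supports. Let $\Pi$ be the optimal plan on geodesics between them, with velocity fields $v_t$. Then $|v_t|(\gamma_t)=d(\gamma_0,\gamma_1)$. For locally Lipschitz $u$ we have $\frac{d}{dt}u(\gamma_t)=du(v_t)(\gamma_t)$ for almost every $(\gamma,t)$. For regular $u$, the map $t\mapsto u(\gamma_t)$ is of class $C^2$ from $[0,1]$ to $L^2(\Pi)$, with second derivative $\Hess u(v_t,v_t)(\gamma_t)$ \cite{G18,GT}. If instead $\mu_1=\delta_z$, the same statements hold on $[0,t_0]$ for each $t_0<1$, since the intermediate densities are bounded. In that case $v_0=-\nabla(d_z^2/2)$.

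\subsection{The target}

Put $\partial=\partial Y_1\times\dots\times\partial Y_k$ and fix $o\in\tY$. For $\xi\in\partial$ let
\[
B_\xi=\sum_i\frac{h_i}{h_0}B^i_{\xi_i},
\]
where the $B^i$ are the Busemann functions of the factors, normalized to vanish at $o$. Then $B_\xi$ is smooth and convex, and $|\nabla B_\xi|=1$. For $y\in\tY$, let $\nu_y$ be the product of the visual probability measures seen from $y$.

Call a probability measure $\sigma$ on $\partial$ \emph{diffuse} if none of its $k$ marginals has an atom. For such $\sigma$, the function $\int B_\xi\,d\sigma$ is proper and has positive definite Hessian \cite{BCG95,CF}. Its minimum point is the \emph{barycenter} $\bary(\sigma)$. The map $\bary$ is equivariant. It is continuous for weak convergence of diffuse measures, because the convex functions then converge locally uniformly. At any point of $\tY$ set
\[
H_\sigma=\int dB_\xi\otimes dB_\xi\,d\sigma,\qquad K_\sigma=\int\Hess B_\xi\,d\sigma .
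\]

\begin{Lemma}[\cite{BCG95,Ruan,CF}]\label{lem:BCG}
For diffuse $\sigma$,
\[
\frac{(\det H_\sigma)^{1/2}}{\det K_\sigma}\le\Big(\frac{\sqrt n}{h_0}\Big)^n .
\]
Equality implies $H_\sigma=\frac1nI$ and $K_\sigma=\frac{h_0}{n}I$.
\end{Lemma}

\begin{proof}
For $k=1$ this is \cite[Appendix B]{BCG95}, together with \cite{Ruan} for the Cayley plane. In general, let $H_i,K_i$ be the forms of the marginals. Then $K_\sigma=\bigoplus(h_i/h_0)K_i$, and the diagonal blocks of $H_\sigma$ are $(h_i/h_0)^2H_i$. Fischer's inequality bounds the quotient by $\prod(\sqrt{n_i}/h_i)^{n_i}=(\sqrt n/h_0)^n$. Equality forces $H_\sigma$ to be block diagonal, with $H_i=I/n_i$ and $K_i=(h_i/n_i)I$.
\end{proof}

We write $c_Y=(h_0^2/4n)^{n/2}$, so that $\E(\tY)=c_Y\Vol(Y)$.

\section{Spherical volume and the fibre class}\label{sec:T}

\subsection{The invariants}

For a countable group $\Gamma$, let $S_\Gamma$ be the unit sphere of the real Hilbert space $\ell^2(\Gamma;\ell^2(\mathbf N))$, with the left regular action.

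\begin{Definition}
A \emph{$\Gamma$-model} consists of a smooth manifold $W$, a principal $\Gamma$-covering $\bW\to W$, and a smooth equivariant map $\Phi:\bW\to S_\Gamma$. The pulled back form $g_\Phi\ge0$ descends to $W$. For a compactly supported integral $j$-cycle $C$ in $W$, put
\[
\Vol_\Phi(C)=\int\sqrt{\det(g_\Phi|_{TC})}\;d\|C\| .
\]
This is independent of the auxiliary Riemannian metric used to compute it. For $\alpha\in H_j(\Gamma;\Z)$, the \emph{spherical volume} $T(\Gamma,\alpha)$ is the infimum of $\Vol_\Phi(C)$ over all models and all cycles $C$ that the classifying map of $\bW$ sends to $\alpha$.
\end{Definition}

This is the homological invariant of \cite{BCG91,Song}, in a form suited to slicing. We have $T(\Gamma,-\alpha)=T(\Gamma,\alpha)$, and $T(\Gamma,\alpha)=|\alpha|$ when $j=0$.

Tensor products of unit vectors give $g_{\Phi_1\otimes\Phi_2}=g_{\Phi_1}\oplus g_{\Phi_2}$. Hence
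\begin{equation}\label{eq:sub}
T(\Gamma_1\times\Gamma_2,\alpha_1\times\alpha_2)\le T(\Gamma_1,\alpha_1)\,T(\Gamma_2,\alpha_2).
\end{equation}

Now let $p:\Gamma\to\pi_1(Y)$ be onto, with kernel $\Lambda$. Let $\mathsf u$ be the orientation class in
\[
H^n(\pi_1Y;\Z[\pi_1Y])=H^n_c(\tY;\Z).
\]
The \emph{fibre class} of $\alpha\in H_{n+m}(\Gamma;\Z)$ is
\[
\alpha_\Lambda=p^*\mathsf u\cap\alpha\ \in\ H_m(\Gamma;\Z[\Gamma/\Lambda])=H_m(\Lambda;\Z).
\]

Its geometric meaning is as follows. Suppose that $C\subset W$ represents $\alpha$ and that $F:\bW\to\tY$ is smooth and $p$-equivariant. We also write $F$ for the induced map $W\to Y$. For almost every $y\in Y$, the slice $C_y=\langle C,F,y\rangle$ is an integral $m$-cycle \cite[\S4.3]{Fed}. The covering $\bW/\Lambda\to W$ is the pull-back of $\tY\to Y$. So a lift of $y$ determines a lift of $C_y$ to $\bW/\Lambda$. Since $\mathsf u$ is dual to a point, the lifted slice represents $\pm\alpha_\Lambda$. In particular, the fibre class of the total space of a bundle over $Y$ is $\pm$ the fundamental class of its fibre.

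Finally, let $X$, $\bX$ and $\Gamma$ be as in Theorem~\ref{thm:main}. There is a Lipschitz map $f_0:X\to W_0$ to a manifold with a $\Gamma$-covering that pulls back to $\bX$. For instance, map $X$ to the nerve of a finite cover by small balls, and thicken the nerve in a Euclidean space. The cycle $f_{0\#}[X]$ defines a class $[X]\in H_N(\Gamma;\Z)$. The usual homotopy argument shows that it does not depend on $f_0$.

\subsection{Entropy bounds spherical volume}

Fix $x_0\in\bX$. Call a locally Lipschitz function $\psi\ge0$ on $\bX$ \emph{admissible} if its translates have no common zero and
\[
\psi+|\nabla\psi|\le Ce^{-s\,d(\cdot,x_0)/2}
\]
for some $C$ and some $s>h(\bX)$. The series $\sum_\gamma e^{-s\,d(x,\gamma x_0)}$ converges locally uniformly. So
\[
\Psi(x)=\frac{(\psi(\gamma^{-1}x))_{\gamma\in\Gamma}}{\|(\psi(\gamma^{-1}x))_{\gamma\in\Gamma}\|_{\ell^2}}
\]
is an equivariant Lipschitz map to the unit sphere of $\ell^2(\Gamma)$. Put $g_\Psi=\sum_\gamma d\Psi_\gamma\otimes d\Psi_\gamma$.

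Multiplying $\psi$ by $\min\{1,(R-d(\cdot,x_0))_+\}$ gives compactly supported admissible functions for large $R$. Their maps converge to $\Psi$ as $R\to\infty$, uniformly and with uniformly convergent differentials.

\begin{Lemma}\label{lem:model}
Suppose that $\psi$ is admissible with compact support. Then there are a $\Gamma$-model $(W,\Phi)$ and a Lipschitz map $j:X\to W$, with an equivariant lift $\bar j$, such that $\Psi=\Phi\circ\bar j$ and $j_\#[X]$ represents $[X]$.
\end{Lemma}

\begin{proof}
Let $\bar f_0:\bX\to\bW_0$ lift $f_0$. Choose finitely many $\theta_i\in C_c^\infty(\bW_0)$, each with support disjoint from its nontrivial translates, such that $\sum_{i,\gamma}\theta_i(\gamma^{-1}w)^2=1$ on $\bar f_0(\bX)$. For $\delta\in\Gamma$ define
\[
t_{i,\delta}(x)=\sum_\gamma\theta_i(\gamma^{-1}\bar f_0x)\,\psi(\delta^{-1}\gamma^{-1}x).
\]
These functions are Lipschitz and $\Gamma$-invariant, and only finitely many are nonzero. They form a map $t:X\to\R^\ell$. On $\bW_0\times\R^\ell$ put
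\[
\Phi_0(w,t)(\eta)=\sum_{i,\gamma}\theta_i(\gamma^{-1}w)\,t_{i,\gamma^{-1}\eta},\qquad \eta\in\Gamma .
\]
This is a smooth equivariant map to $\ell^2(\Gamma)$. For each $i$, at most one $\gamma$ contributes, so $\Phi_0(\bar f_0x,t(x))(\eta)=\psi(\eta^{-1}x)$. Take $\bW=\{\Phi_0\ne0\}$, $\Phi=\Phi_0/\|\Phi_0\|$ and $j=(f_0,t)$.
\end{proof}

\begin{Proposition}\label{prop:TE}
$T(\Gamma,[X])\le\E(\bX)$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:model}, the area formula and truncation,
\[
T(\Gamma,[X])\le\int_X\sqrt{\det g_\Psi}\,d\HN
\]
for every admissible $\psi$. For $\psi=e^{-s\,d(\cdot,x_0)/2}$ we have $\operatorname{tr}g_\Psi\le s^2/4$. Hence $\sqrt{\det g_\Psi}\le(s^2/4N)^{N/2}$. Let $s\downarrow h(\bX)$.
\end{proof}

\section{The natural maps and the inequalities}\label{sec:ineq}

\subsection{The natural maps}

Let $(W,\Phi)$ be a $\Gamma$-model. For $w\in\bW$ put
\[
\sigma_w=\sum_\gamma|\Phi(w)(\gamma)|^2\,\nu_{p(\gamma)o},\qquad F_\Phi(w)=\bary(\sigma_w).
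\]
The measure $\sigma_w$ is diffuse, and it depends smoothly on $w$ in total variation norm. By the implicit function theorem, $F_\Phi$ is smooth. It is also $p$-equivariant.

Differentiating $\int\nabla B_\xi(F_\Phi(w))\,d\sigma_w=0$ gives
\begin{equation}\label{eq:dF}
dF_\Phi=-2K^{-1}A^*\,d\Phi,\qquad
(Av)(\gamma)=\Big(\int dB_\xi(v)\,d\nu_{p(\gamma)o}\Big)\Phi(w)(\gamma).
\end{equation}
Here $v\in T_{F_\Phi(w)}\tY$ and $K=K_{\sigma_w}$. By Jensen's inequality, $A^*A\le H_{\sigma_w}$.

In the same way, an admissible function gives an equivariant map $F_\Psi:\bX\to\tY$. It is Lipschitz, since the measures are Lipschitz in total variation and $K$ is locally bounded below. It satisfies \eqref{eq:dF} almost everywhere.

Let $V$ be a Euclidean space of dimension $N=n+m$, with unit $N$-vector $e$. Let $L:V\to T_y\tY$ be linear, and let $q\ge0$ be a quadratic form on $V$. Define $\J(L,q)$ to be the $q$-norm of the $m$-vector obtained by contracting $e$ with $L^*\mathrm{vol}_Y$. The function $\J$ is continuous. For $q>0$,
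\begin{equation}\label{eq:J}
\J(L,q)=\det(Lq^{-1}L^*)^{1/2}\,\sqrt{\det q}.
\end{equation}

\begin{Lemma}\label{lem:jac}
On every $N$-plane $V\subset T_w\bW$,
\[
c_Y\,\J(dF_\Phi|_V,\,g_\Phi|_V)\le\sqrt{\det(g_\Phi|_V)} .
\]
The same inequality holds almost everywhere for $F_\Psi$ and $g_\Psi$.
\end{Lemma}

\begin{proof}
Put $D=d\Phi|_V$, $L=dF_\Phi|_V$ and $q_\varepsilon=D^*D+\varepsilon I$. Then $Dq_\varepsilon^{-1}D^*\le I$. By \eqref{eq:dF},
\[
Lq_\varepsilon^{-1}L^*\le4K^{-1}H_{\sigma_w}K^{-1}.
\]
Lemma~\ref{lem:BCG} and \eqref{eq:J} give $\J(L,q_\varepsilon)\le(2\sqrt n/h_0)^n\sqrt{\det q_\varepsilon}$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Slicing}

\begin{Proposition}\label{prop:slice}
If the cycle $C\subset W$ represents $\alpha\in H_N(\Gamma;\Z)$, then\[
\Vol(Y)\,T(\Lambda,\alpha_\Lambda)\le\int\J(dF_\Phi|_{TC},g_\Phi|_{TC})\,d\|C\|\le c_Y^{-1}\Vol_\Phi(C).
\]
Likewise, for every admissible function on $\bX$,
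\begin{equation}\label{eq:sliceX}
\Vol(Y)\,T(\Lambda,[X]_\Lambda)\le\int_X\J(dF_\Psi,g_\Psi)\,d\HN\le c_Y^{-1}\int_X\sqrt{\det g_\Psi}\,d\HN .
\end{equation}
\end{Proposition}

\begin{proof}
As a representation of $\Lambda$, the space $\ell^2(\Gamma;\ell^2(\mathbf N))$ is isomorphic to $\ell^2(\Lambda;\ell^2(\mathbf N))$. So the covering $\bW\to\bW/\Lambda$, with the same map $\Phi$, is a $\Lambda$-model. Almost every slice $C_y=\langle C,F_\Phi,y\rangle$ lifts to a cycle in this model representing $\pm\alpha_\Lambda$. Therefore
\[
\Vol_\Phi(C_y)\ge T(\Lambda,\alpha_\Lambda).
\]
By the coarea formula for slices \cite[4.3.8]{Fed},
\[
\int_Y\Vol_\Phi(C_y)\,dy=\int\J(dF_\Phi|_{TC},g_\Phi|_{TC})\,d\|C\| .
\]
Together with Lemma~\ref{lem:jac}, this proves the first assertion.

For compactly supported $\psi$, apply it to $C=j_\#[X]$ from Lemma~\ref{lem:model}, and use the area formula. For general $\psi$, truncate. The natural maps converge, and so do their differentials by \eqref{eq:dF}. The integrands are uniformly bounded by Lemma~\ref{lem:jac}, so we may pass to the limit.
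\end{proof}

\subsection{Proof of Theorem~\ref{thm:hom} and of inequality \eqref{eq:main}}

Taking the infimum in Proposition~\ref{prop:slice} gives
\[
T(\Gamma,\alpha)\ge\E(\tY)\,T(\Lambda,\alpha_\Lambda).
\]
With $\Lambda$ trivial this says that $T(Y)\ge\E(\tY)$. Proposition~\ref{prop:TE} gives the reverse inequality. This proves \eqref{eq:hom}.

The fibre class of $[Y]\times\beta$ is $\pm\beta$, so the product formula follows from \eqref{eq:hom} and \eqref{eq:sub}. Finally, \eqref{eq:main} follows from \eqref{eq:hom} and Proposition~\ref{prop:TE}. \qed

\section{Rigidity}\label{sec:rigid}

Assume that both sides of \eqref{eq:main} are equal and positive. Put $h=h(\bX)>0$, and scale $X$ so that
\[
\frac{h^2}{N}=\frac{h_0^2}{n}.
\]
Let $a=\sqrt{n/N}$. The argument rests on the following proposition, proved in Section~\ref{sec:limit}.

\begin{Proposition}\label{prop:limit}
There are a $p$-equivariant Lipschitz map $F:\bX\to\tY$, a compact set $\Sigma$ of pairs $\omega=(b,\xi)$, and a probability measure $\lambda$ with support $\Sigma$. Here $b$ is a $1$-Lipschitz function on $\bX$ and $\xi\in\partial$. They have the following properties.
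\begin{enumerate}
\item[(i)] For $(b,\xi)\in\Sigma$, we have $|\nabla b|=1$ and $e^{-hb}$ is harmonic. The gradient $\nabla b\in L^2_{\rm loc}$ depends continuously on $(b,\xi)$.
\item[(ii)] Each $\lambda_x=e^{-hb(x)}\lambda$ is a probability measure. For almost every $x$,
\[
\int db\otimes db\;d\lambda_x=\frac gN\quad\text{at }x,\qquad
\int dB_\xi\otimes dB_\xi\;d\lambda_x=\frac{g_Y}n\quad\text{at }F(x).
\]
\item[(iii)] Almost everywhere, $dF\,dF^*=I$. For each $(b,\xi)\in\Sigma$, almost everywhere, $db\circ dF^*=a\,dB_\xi$.
\end{enumerate}
\end{Proposition}

We call $\ker dF$ \emph{vertical} and its orthogonal complement \emph{horizontal}. By (iii) and (R1), $F$ is $1$-Lipschitz. For smooth functions $\phi,\phi'$ on $\tY$,
\begin{equation}\label{eq:pull}
\ip{\nabla(\phi\circ F)}{\nabla(\phi'\circ F)}=\ip{\nabla\phi}{\nabla\phi'}\circ F .
\end{equation}

\subsection{The map $F$ is totally geodesic}

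\begin{Lemma}\label{lem:hess}
Let $\phi\in C^\infty(\tY)$ and $u=\phi\circ F$. Then $u$ is regular, and
\[
\Delta u=(\Delta\phi)\circ F,\qquad \Hess u=F^*\Hess\phi .
\]
\end{Lemma}

\begin{proof}
Put $k_\xi=\ip{\nabla\phi}{\nabla B_\xi}\circ F$. By (iii), $db(\nabla u)=a k_\xi$. By (ii),
\[
\nabla u=N\int db(\nabla u)\,\nabla b\;d\lambda_x=-\frac{Na}{h}\int k_\xi\,\nabla e^{-hb}\,d\lambda .
\]
Take the distributional divergence, using that $e^{-hb}$ is harmonic. Since $\nabla_{\nabla B_\xi}\nabla B_\xi=0$, we get
\[
\Delta u=Na\int db(\nabla k_\xi)\,d\lambda_x
=Na^2\int\Hess\phi(\nabla B_\xi,\nabla B_\xi)\,d\lambda_x=(\Delta\phi)\circ F .
\]
The last step uses $Na^2=n$ and (ii). Thus $u$ is regular.

By (i), $\Delta b=h$. For $\omega=(b,\xi)\in\Sigma$, the function
\[
f_\omega=b-a\,B_\xi\circ F
\]
is therefore regular, with local bounds independent of $\omega$. By (iii), $\nabla f_\omega$ is the vertical part of $\nabla b$. Hence
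\begin{equation}\label{eq:iso}
|\nabla f_\omega|^2=1-a^2,\qquad N\int df_\omega\otimes df_\omega\;d\lambda_x=g|_{\ker dF}.
\end{equation}
In particular, the gradients of countably many $f_\omega$ span the vertical space almost everywhere.

We now apply \eqref{eq:koszul}. If $u_1$ and $u_2$ are both pulled back from $\tY$, then \eqref{eq:pull} shows that $\Hess u=F^*\Hess\phi$ on horizontal vectors. If $u_1$ is pulled back and $u_2=f_\omega$, all three terms vanish. It remains to show that the restriction $S$ of $\Hess u$ to the vertical space is zero.

Write $G_{\omega\omega'}=\ip{\nabla f_\omega}{\nabla f_{\omega'}}$. By \eqref{eq:koszul},
\begin{equation}\label{eq:S}
dG_{\omega\omega'}(\nabla u)=-2S(\nabla f_\omega,\nabla f_{\omega'}).
\end{equation}
Since $G_{\omega\omega}$ is constant, $S(\nabla f_\omega,\nabla f_\omega)=0$. By \eqref{eq:iso}, for $\omega_1,\omega_2\in\Sigma$,
\[
G_{\omega_1\omega_2}=N\int G_{\omega_1\omega}\,G_{\omega\omega_2}\,e^{-hb}\,d\lambda(\omega).
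\]
The integrand is bounded in $W^{1,2}_{\rm loc}$ uniformly in $\omega$, by (R3). So we may differentiate under the integral in the direction $\nabla u$. Using \eqref{eq:S}, and then \eqref{eq:iso} again, we obtain
\[
-2S(\nabla f_{\omega_1},\nabla f_{\omega_2})=-4S(\nabla f_{\omega_1},\nabla f_{\omega_2})-hN\int db(\nabla u)\,G_{\omega_1\omega}G_{\omega\omega_2}\,d\lambda_x .
\]
In other words,
\[
S=-\frac{hN}2\int db(\nabla u)\;df_\omega\otimes df_\omega\;d\lambda_x .
\]
Pairing this identity with $S$ gives
\[
|S|^2=-\frac{hN}2\int db(\nabla u)\,S(\nabla f_\omega,\nabla f_\omega)\,d\lambda_x=0 . \qedhere
\]
\end{proof}

\subsection{Equality case in Theorem~\ref{thm:main}}

Since $F$ is $1$-Lipschitz, we may define
\[
\rho(x,z)=\big(d(x,z)^2-d_Y(Fx,Fz)^2\big)^{1/2}.
\]
We show that $\rho$ is a pseudometric, and that it supplies the second factor.

\smallskip\noindent\emph{Step 1: geodesics.}
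Let $\Pi$ be a plan as in (R4). Apply (R4) and Lemma~\ref{lem:hess} to global coordinate functions on $\tY$. For almost every $\gamma$, the curve $F\circ\gamma$ has velocity $dF(v_t)$ and satisfies the geodesic equation. As $\tY$ is a Hadamard manifold,
\[
|dF(v_t)|=d_Y(F\gamma_0,F\gamma_1).
\]
So the vertical part of $v_t$ has norm $\rho(\gamma_0,\gamma_1)$.

Let $k$ be locally Lipschitz, with vertical gradient of norm at most $1$. Then $|k(\gamma_1)-k(\gamma_0)|\le\rho(\gamma_0,\gamma_1)$ for almost every $\gamma$. Take $\mu_0,\mu_1$ uniform on shrinking balls about two points. By continuity,
\begin{equation}\label{eq:k}
|k(x)-k(x')|\le\rho(x,x')\qquad\text{for all }x,x'\in\bX .
\end{equation}

\smallskip\noindent\emph{Step 2: the triangle inequality.}
Fix $z$ and take $\mu_1=\delta_z$. For almost every $\gamma$, the curve $F\circ\gamma$ is the geodesic from $F\gamma_0$ to $Fz$. Comparing initial velocities gives
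\[
dF\big(\nabla(d_z^2/2)\big)=\nabla\big(d_Y(\cdot,Fz)^2/2\big)\circ F
\]
almost everywhere. Thus the gradient of $D_z=\rho(\cdot,z)^2/2$ is the vertical part of $\nabla(d_z^2/2)$, and $|\nabla D_z|^2=2D_z$.

Apply \eqref{eq:k} to $k=(2D_z+\varepsilon)^{1/2}$ and let $\varepsilon\to0$. This gives
\[
|\rho(x,z)-\rho(x',z)|\le\rho(x,x').
\]
So $\rho$ is a pseudometric. Let $\bZ$ be the associated metric space. Since $d^2=d_Y^2+\rho^2$, the natural map $\bX\to\tY\times\bZ$ is an isometric embedding.

\smallskip\noindent\emph{Step 3: surjectivity.}
Fix $z$ and $\varepsilon>0$, and put $k=(\varepsilon-D_z)_+$. The set $\{k>0\}$ meets the $F$-preimage of any compact set in a bounded set. So $\mu=F_*(k\,\HN)$ is a nonzero Radon measure on $\tY$. For $\phi\in C_c^\infty(\tY)$, Lemma~\ref{lem:hess} gives
\[
\int\Delta\phi\,d\mu=\int k\,\Delta(\phi\circ F)\,d\HN=-\int\ip{\nabla k}{\nabla(\phi\circ F)}\,d\HN=0,
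\]
because $\nabla k$ is vertical. The density of $\mu$ is therefore a nonzero nonnegative harmonic function, and so it is positive.

Hence $F(\{D_z<\varepsilon\})$ is dense in $\tY$ for each $\varepsilon$. Since $\bX$ is proper, every $y\in\tY$ equals $F(x)$ for some $x$ with $\rho(x,z)=0$. This proves that $\bX=\tY\times\bZ$. The group $\Gamma$ preserves $\rho$, and $F$ is equivariant, so the action is as stated. If $m=0$, the vertical space is zero, and Step 1 gives $\rho=0$.

\smallskip\noindent\emph{Step 4: smooth sources.}
Let $X$ be a Riemannian manifold and $m>0$. By Lemma~\ref{lem:hess} and elliptic regularity, $F$ is smooth. Thus $Z=\bZ/\Lambda$ is a closed Riemannian $m$-manifold, and $X=(\tY\times Z)/\pi_1(Y)$. Here $\pi_1(Y)$ acts on $Z$ by isometries.

We have $h^2=h_0^2+h(\bZ)^2$, so $h(\bZ)^2/m=h_0^2/n$. It follows that $\E(\bX)=\E(\tY)\,\E(\bZ)$. Hence $\E(\bZ)=T(\Lambda,[Z])>0$.

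Suppose that the isometry group of $Z$ were infinite. Then $Z$ would carry a nontrivial circle action. By Paternain--Petean \cite{PP}, it would have metrics of unit volume and arbitrarily small topological entropy. Topological entropy bounds volume entropy from above \cite{Manning}, so this contradicts Proposition~\ref{prop:TE}. The isometry group is therefore finite. The kernel of the action of $\pi_1(Y)$ on $Z$ defines the required finite cover $Y'$. \qed

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:deg}]
We may assume that $f$ is Lipschitz. Its degree is defined by $f_\#[X]=(\deg f)[Y]$. Let $\Gamma=f_*\pi_1(X)$, and lift $f$ to $f':X\to Y'=\tY/\Gamma$. Since $\deg f\ne0$, the manifold $Y'$ is compact, and
\[
|\deg f'|\Vol(Y')=|\deg f|\Vol(Y).
\]
Apply Theorem~\ref{thm:main} with target $Y'$ and trivial $\Lambda$. This gives the inequality. In the case of equality it gives, after scaling, a $\Gamma$-equivariant isometry $\bX\to\tY$. The induced isometry $X\to Y'$ is homotopic to $f'$ along geodesics. The converse is immediate.
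\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bundle}]
Since $Y$ is aspherical, the kernel of $\pi_1(E)\to\pi_1(Y)$ is $\Lambda=\pi_1(Z)$. The fibre class of $[E]$ is $\pm[Z]$. Now apply Theorem~\ref{thm:main} to $\widetilde E$. In the case of equality, the outer action of $\pi_1(Y)$ on $\Lambda$ factors through the finite isometry group found in Step 4.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
By Pieroni \cite{Pieroni}, the infimum of $\E(\widetilde Z)$ over all metrics is $3^{-3/2}v(Z)$. By Song \cite{Song}, the same number is the infimum of the masses of cycles representing $[Z]$ in the unit sphere of $\ell^2(\pi_1Z)$ modulo $\pi_1(Z)$.

The group $\pi_1(Z)$ is torsion-free, so it acts freely on that sphere. Taking the norm of each coordinate is a $1$-Lipschitz equivariant map from $S_{\pi_1Z}$ to that sphere. Hence $T(Z)\ge3^{-3/2}v(Z)$, and Corollary~\ref{cor:bundle} gives the lower bound.

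For the upper bound, fix a metric on $Z$ and scale it in the product. The infimum of the normalized entropy over these scalings is $\E(\tY)\,\E(\widetilde Z)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:limit}}\label{sec:limit}

We keep the assumptions of Section~\ref{sec:rigid}. Write $\tau=T(\Lambda,[X]_\Lambda)$, so that
\begin{equation}\label{eq:equal}
\Big(\frac{h^2}{4N}\Big)^{N/2}\HN(X)=\E(\bX)=c_Y\Vol(Y)\,\tau .
\end{equation}

\subsection{The limit measure}

For $\gamma\in\Gamma$ let $b_\gamma=d(\cdot,\gamma x_0)-d(x_0,\gamma x_0)$. Let $\mathcal B$ be the closure of $\{b_\gamma\}$ under locally uniform convergence. It is compact. The group $\Gamma$ acts on it by
\[
(\gamma b)(x)=b(\gamma^{-1}x)-b(\gamma^{-1}x_0).
\]

By (R2), on any fixed ball all but finitely many $b\in\mathcal B$ have Laplacian bounded above by a fixed constant. They are also $1$-Lipschitz, so their Laplacians have uniformly bounded mass on smaller balls. For a cut-off function $\chi$ and two such functions $b,b'$, integration by parts gives
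\[
\int\chi\,|\nabla(b-b')|^2\le C\sup_{\operatorname{supp}\chi}|b-b'| .
\]
Thus $b\mapsto\nabla b$ is continuous from $\mathcal B$ to $L^2_{\rm loc}$. In particular $|\nabla b|=1$ almost everywhere, for every $b\in\mathcal B$.

For $s>h$, let $\lambda^s$ be the probability measure on $\mathcal B\times\partial$ proportional to
\[
\sum_\gamma e^{-s\,d(x_0,\gamma x_0)}\,\delta_{b_\gamma}\otimes\nu_{p(\gamma)o}.
\]
Let $\lambda^s_x$ be the probability measure proportional to $e^{-sb(x)}\lambda^s$. Along a sequence $s\downarrow h$, the measures $\lambda^s$ converge weakly to a probability measure $\lambda$. Let $\Sigma$ be its support, and put
\[
M(x)=\int e^{-hb(x)}d\lambda,\qquad \lambda_x=M(x)^{-1}e^{-hb(x)}\lambda .
\]
Then $\lambda^s_x\to\lambda_x$ weakly, and $\gamma_*\lambda_x=\lambda_{\gamma x}$.

We will use the following consequence of weak convergence on a compact space. If $\Theta$ is a continuous map from $\mathcal B\times\partial$ to $L^1_{\rm loc}$, then $\int\Theta\,d\lambda^s\to\int\Theta\,d\lambda$ in $L^1_{\rm loc}$. It applies to integrands that are polynomial in $\nabla b$ with continuous coefficients.

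\subsection{Isotropy and harmonicity}

Let $\chi$ be a compactly supported Lipschitz function on $\bX$, and let $\theta\in C(\mathcal B)$. The function
\[
\varphi(x,b)=\sum_\gamma\chi(\gamma^{-1}x)\,\theta(\gamma^{-1}b)
\]
is bounded, $\Gamma$-invariant and uniformly Lipschitz in $x$. Let $e$ be the identity of $\Gamma$. For small $|t|$, the function
\[
\psi_{s,t}(x)=e^{-s\,d(x,x_0)/2}\big(1+t\varphi(x,b_e)\big)
\]
is admissible. Its form $g_{s,t}$ is the pull-back of the metric of the unit sphere of $L^2(\lambda^s)$ under the normalization of $x\mapsto e^{-sb(x)/2}(1+t\varphi(x,b))$.

These forms are uniformly bounded. As $s\downarrow h$ they converge in $L^1$ to the form $g_t$ defined by the same formula with $h$ and $\lambda$. By \eqref{eq:sliceX} and \eqref{eq:equal},
\begin{equation}\label{eq:V}
V(t):=\int_X\sqrt{\det g_t}\,d\HN\ \ge\ \E(\bX).
\end{equation}

At $t=0$,
\[
g_0=\frac{h^2}4\Big(\int db\otimes db\,d\lambda_x-\beta\otimes\beta\Big),\qquad
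\beta=\int db\,d\lambda_x=-\frac1h\,d\log M .
\]
Its trace is $\frac{h^2}4(1-|\beta|^2)$. The arithmetic--geometric mean inequality gives $V(0)\le\E(\bX)$, so equality holds in \eqref{eq:V} at $t=0$. It follows that $\beta=0$, hence $M\equiv1$, and
\begin{equation}\label{eq:iso0}
\int db\otimes db\;d\lambda_x=\frac gN,\qquad g_0=\frac{h^2}{4N}\,g
\end{equation}
almost everywhere.

Now $t=0$ minimizes $V$, and $g_0$ is a constant multiple of $g$. So the derivative of $\int_X\operatorname{tr}g_t$ vanishes at $t=0$. Put $\zeta=e^{-hb/2}$. Using $\int\zeta^2d\lambda=1$ and $|\nabla\zeta|^2=\frac{h^2}4\zeta^2$, we find
\[
\frac d{dt}\Big|_{t=0}\operatorname{tr}g_t
=2\int\Big(\ip{\nabla\zeta}{\nabla(\zeta\varphi)}-\frac{h^2}4\zeta^2\varphi\Big)d\lambda
=\int\ip{\nabla e^{-hb}}{\nabla\varphi}\,d\lambda .
\]
Integrate over a fundamental domain, and unfold the sum defining $\varphi$ by the equivariance of $\lambda_x$. We obtain
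\[
\int\theta(b)\Big(\int_{\bX}\ip{\nabla e^{-hb}}{\nabla\chi}\,d\HN\Big)d\lambda=0 .
\]
The inner integral is continuous in $b$, and $\theta$ is arbitrary. So it vanishes on $\Sigma$, for every $\chi$. Thus $e^{-hb}$ is harmonic for all $(b,\xi)\in\Sigma$. This proves (i) and the first identity of (ii).

\subsection{The limit natural map}

Let $\sigma_x$ be the marginal of $\lambda_x$ on $\partial$. We claim that it is diffuse.

For $\eta\in\partial Y_i$, the function $m_{i,\eta}(x)=\lambda_x\{\xi_i=\eta\}$ is harmonic. If it is nonzero, its logarithm is $h$-Lipschitz. The supremum of all these functions is therefore continuous, and it is $\Gamma$-invariant. If it is not zero, its maximum is attained by some $m_{i,\eta}$, because atoms have summable masses. By the strong maximum principle, this $m_{i,\eta}$ is constant.

By equivariance, all points in the $\pi_1(Y)$-orbit of $\eta$ then carry the same positive mass. So the orbit is finite. This contradicts the Borel density theorem, and the claim follows.

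Define $F(x)=\bary(\sigma_x)$. As in Section~\ref{sec:ineq}, this map is equivariant and Lipschitz. Differentiating $\int\nabla B_\xi(F(x))\,e^{-hb(x)}d\lambda=0$ gives
\begin{equation}\label{eq:dFlim}
dF=h\,K_{\sigma_x}^{-1}\int\nabla B_\xi\otimes db\;d\lambda_x
\end{equation}
almost everywhere.

Let $F_s$ be the natural map of $\psi_{s,0}$. Then $F_s(x)$ is the barycenter of the marginal of $\lambda_x^s$, so $F_s\to F$ pointwise. The differential $dF_s$ is given by \eqref{eq:dFlim}, with $s$, $F_s$ and $\lambda^s_x$ in place of $h$, $F$ and $\lambda_x$. Hence $dF_s\to dF$ locally in measure.

By Lemma~\ref{lem:jac}, the functions $\J(dF_s,g_{s,0})$ are uniformly bounded. Passing to the limit in \eqref{eq:sliceX} gives
\[
\Vol(Y)\,\tau\le\int_X\J(dF,g_0)\,d\HN .
\]
Our normalization gives $c_Y=(h^2/4N)^{n/2}$. By \eqref{eq:J}, \eqref{eq:equal} and \eqref{eq:iso0}, the last inequality becomes
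\begin{equation}\label{eq:avg}
\HN(X)\le\int_X\det(dF\,dF^*)^{1/2}\,d\HN .
\end{equation}

\subsection{Equality in the Jacobian estimate}

At almost every $x$, define
\[
\begin{aligned}
U&:T_x\bX\to L^2(\lambda_x), & Uv&=\sqrt N\,db(v),\\
A&:T_{F(x)}\tY\to L^2(\lambda_x), & Aw&=dB_\xi(w).
\end{aligned}
\]
By \eqref{eq:iso0}, $U$ is an isometric embedding. Also $A^*A=H_{\sigma_x}$. Formula \eqref{eq:dFlim} reads
\[
dF=\frac{h_0}{\sqrt n}\,K_{\sigma_x}^{-1}A^*U .
\]
By Lemma~\ref{lem:BCG},
\[
\det(dF\,dF^*)=\Big(\frac{h_0^2}n\Big)^n\frac{\det(A^*UU^*A)}{(\det K_{\sigma_x})^2}
\le\Big(\frac{h_0^2}n\Big)^n\frac{\det H_{\sigma_x}}{(\det K_{\sigma_x})^2}\le1 .
\]
By \eqref{eq:avg}, both inequalities are equalities almost everywhere.

The second equality gives $H_{\sigma_x}=\frac1nI$, which completes (ii). It also gives $K_{\sigma_x}=\frac{h_0}nI$. Since $A^*UU^*A\le A^*A$ and $A^*A$ is positive definite, the first equality gives $UU^*A=A$. Hence $dF=\sqrt n\,A^*U$, and
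\[
dF\,dF^*=nA^*A=I,\qquad U\,dF^*=\sqrt n\,A .
\]

The last identity says that, at almost every $x$, we have $db\circ dF^*=a\,dB_\xi$ for $\lambda$-almost every $(b,\xi)$. By Fubini's theorem and the continuity of $b\mapsto\nabla b$, it holds almost everywhere for each $(b,\xi)\in\Sigma$. This is (iii). \qed

\end{document}
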